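\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\GG{\mathbb{G}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
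\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\tM{\widetilde{M}}
\newcommand\tN{\widetilde{N}}
\newcommand\vt{\vartheta}

\title{Deforming toric Fano varieties to terminal Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Corti, Hacking and Petracci smooth a Gorenstein toric Fano $3$-fold
starting from admissible Minkowski decompositions of the facets of its
polytope. We extend their criterion to all dimensions and to toric Fano
varieties that need not be Gorenstein. Our first result is that, if a
Fano polytope $P$ is the Newton polytope of a Laurent polynomial that is
determined by the combinatorics of its mutations, then $X_P$ has a
$\QQ$-Gorenstein deformation to a Fano variety with terminal
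singularities. Our second result is an explicit smoothing criterion for
$3$-folds, in which the facets carry $0$-mutable polynomials and the
matching condition is a numerical inequality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The results and their context}

Let $P$ be a Fano polytope and $X_P$ the toric variety of its spanning
fan. Corti, Hacking and Petracci~\cite{CHP} prove that $X_P$ is
smoothable if $P$ is reflexive of dimension $3$ and carries admissible
Minkowski decomposition data. This means that every facet is a sum of
$\mathrm{A}$-triangles, subject to a matching condition along certain
edges. They name $\QQ$-Fano $3$-folds and Gorenstein terminal Fano
$4$-folds as the further aims of their programme.

Our first result, Theorem~\ref{thm:main}, places no restriction on the
dimension, the Gorenstein index, or the shape of the facets. It deforms
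$X_P$ to a terminal Fano variety whenever $P$ supports a rigid Laurent
polynomial. The existence of such a deformation is part of a conjecture
of Coates, Kasprzyk, Pitton and Tveiten~\cite[Conjecture~5.1]{CKPT}; see
Remark~\ref{rem:limits} for the comparison. One cannot ask for a smooth
fibre in this generality, because isolated quotient singularities of
dimension at least $3$ do not deform. Our second result,
Theorem~\ref{thm:three}, makes the hypothesis explicit for a class of
Gorenstein $3$-folds strictly larger than that of~\cite{CHP}.

A single mutation gives a deformation of $X_P$ by Ilten~\cite{Il}, who
builds on Altmann~\cite{Al}. For affine toric varieties, the deformations
in the multiples of one degree are described by Filip~\cite{Fi2}. The
difficulty lies in combining different degrees, and then in controlling
the singularities of the general fibre. For surfaces see~\cite{ACC,CKPT}.
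For affine Gorenstein $3$-folds, Filip~\cite{Fi1} constructs a formal
family from a Laurent polynomial and shows that it is a smoothing exactly
when the polynomial is $0$-mutable, in line with a conjecture
of~\cite{CFP}. Gr\"afnitz~\cite{Gr} studies that conjecture by log
geometry. We know of no earlier general criterion in dimension at least
$4$, or for non-Gorenstein $3$-folds.

\subsection{Deforming toric Fano varieties}

Let $N$ be a lattice of rank $d\geq 1$ and $M$ its dual. A \emph{Fano
polytope} is a lattice polytope in $N_\RR$ with primitive vertices and
with the origin in its interior.

\begin{dfn}[\cite{ACGK}]
Let $m\in M$ and $0\neq h\in\CC[m^\perp\cap N]$. Denote by $\mu_{m,h}$
the automorphism $x^v\mapsto x^vh^{\langle m,v\rangle}$ of the fraction
field of $\CC[N]$. A Laurent polynomial $f$ is \emph{mutable} with
respect to $(m,h)$ if $\mu_{m,h}(f)$ is a Laurent polynomial. We call $h$
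the \emph{factor}.

A Laurent polynomial is \emph{normalised} if its coefficients are
non-negative integers and those at the vertices of its Newton polytope
equal $1$.
\end{dfn}

\begin{dfn}
A \emph{pattern} is a finite rooted tree whose edges, oriented away from
the root, are labelled by pairs $(m,Q)$. Here $m\in M$ is primitive and
$Q\subset m^\perp$ is a lattice polytope of positive dimension.

We say that $f$ \emph{follows} the pattern if there are Laurent
polynomials $f_a$ at the nodes, with $f$ at the root, such that for every
edge $a\to b$ with label $(m,Q)$
\[
f_b=\mu_{m,h}(f_a)\quad\text{for some $h$ with}\quad \Newt h=Q
\]
It follows the pattern \emph{positively} if all the $f_a$ and all the
factors can be chosen normalised.
\end{dfn}

\begin{dfn}\label{dfn:rigid}
Let $f\in\CC[N]$ have Newton polytope $P$. We say that $f$ is
\emph{rigid} if only finitely many Laurent polynomials with Newton
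polytope $P$ and constant term $0$ follow positively every pattern that
$f$ follows.
\end{dfn}

\begin{thm}\label{thm:main}
Let $P$ be a Fano polytope of any dimension. Assume that $P$ is the
Newton polytope of a rigid Laurent polynomial. Then $X_P$ has a
$\QQ$-Gorenstein deformation, over an irreducible variety, whose general
fibre is a Fano variety with terminal singularities.

If $P$ is reflexive, the general fibre is Gorenstein. If moreover $d=3$,
then $X_P$ is smoothable.
\end{thm}

The following special case has the form of the theorem of~\cite{CHP} and
holds in every dimension.

\begin{cor}
Let $P$ be a reflexive polytope. For every facet $F$, choose a Minkowski
decomposition $F=\sum F_j$ into lattice polytopes whose only lattice
points are their vertices. Assume that the polynomials
$\prod_j\sum_{v\in F_j\cap N}x^v$ agree on common faces. Then $X_P$
deforms to a Gorenstein terminal Fano variety.
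\end{cor}

\begin{proof}
The products glue to a Laurent polynomial $f$ with constant term $0$. Let
$m_F\in M$ be equal to $-1$ on $F$. Then $f$ follows the pattern that
has, for every $F$, a chain with labels $(m_F,F_j)$, the $F_j$ being
translated into $m_F^\perp$. There is only one normalised polynomial with
Newton polytope $F_j$, so this pattern determines $f$.
\end{proof}

\begin{rem}\label{rem:limits}
\begin{enumerate}[(1)]
\item In~\cite[\S2]{CKPT} the mutations of $f$ are recorded in a graph
labelled by Newton polytopes up to $\mathrm{GL}(N)$, and $f$ is rigid
maximally mutable if its graph is maximal and determines $f$.
Definition~\ref{dfn:rigid} is their idea with different bookkeeping. We
remember the position of the polytopes in $N$, we do not ask that
different branches use different factors, and we allow finitely many
solutions. We do not claim that the two definitions are formally
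equivalent.
\item We do not prove the converse of Theorem~\ref{thm:main}, nor the
other parts of the conjecture, such as the equality of periods. We also
have no analogue of the computation of Betti numbers in~\cite{CHP}.
\end{enumerate}
\end{rem}

\subsection{Smoothing Gorenstein $3$-folds}\label{sec:three}

Let $\varphi$ be a Laurent polynomial in two variables, and fix a rational
line supporting its Newton polygon. Choose affine lattice coordinates in
which $\varphi=\sum_{j\geq0}\varphi_j(x)y^j$, with $\varphi_0$ the part on
that line. For integers $p\geq0$ define
\[
\nu_p(\varphi)=\min_j\bigl(\ord_{x=-1}\varphi_j+pj\bigr)
\]
The same formula defines a valuation on $\CC[x^{\pm1},y]$. Let
$\ell(\varphi)$ be the lattice length of $\Newt\varphi_0$. If $\varphi_0$
is a monomial times a power of $1+x$, put
\[
a(\varphi)=\min\{p\geq1\mid \nu_p(\varphi)=\ell(\varphi)\}
\]

\begin{dfn}
An irreducible Laurent polynomial $\varphi$ in two variables, with vertex
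coefficients $1$, is \emph{tight} in the following two cases:
\begin{enumerate}[(a)]
\item $\Newt\varphi$ is a segment of length $1$;
\item $\Newt\varphi$ is a polygon, $\varphi$ has binomial coefficients
along every edge, and no other $\varphi'$ with the same Newton polygon
and vertex coefficients satisfies $\nu_p(\varphi')\geq\nu_p(\varphi)$ for
all edges and all $p\geq1$.
\end{enumerate}
\end{dfn}

By~\cite[Theorem~3.5]{CFP}, an irreducible $0$-mutable polynomial is
determined up to a scalar by the mutations that it admits, so it is
tight. The simplest tight polynomials are $1+x$ and $(1+x)^{n+1}+y$, with
$n\geq0$, in any coordinates. Their Newton polygons are the
$\mathrm{A}$-triangles of~\cite{CHP}, and we call them
\emph{$\mathrm{A}$-polynomials}. For these, $a(\varphi)=\ell(\varphi)$
whenever $\ell(\varphi)\geq1$.

As in~\cite{CHP}, an edge $e$ of a reflexive $3$-polytope has length
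$\ell_e$, and it is \emph{dull} if the dual edge has length $1$.

\begin{thm}\label{thm:three}
Let $P$ be a $3$-dimensional reflexive polytope. For every facet $F$,
choose a product $f_F$ of tight polynomials with Newton polygon $F$. For
every dull edge $e=F\cap G$, and all irreducible factors $\varphi$ of
$f_F$ and $\psi$ of $f_G$ that have positive length along $e$, assume
that
\begin{equation}\label{eq:matching}
a(\varphi)+a(\psi)\leq\ell_e+1
\end{equation}
and that, if equality holds, each of $\varphi$ and $\psi$ is an
$\mathrm{A}$-polynomial or has length $1$ along $e$.

Then the $f_F$ glue to a rigid Laurent polynomial, and $X_P$ is
smoothable.
\end{thm}

\begin{exa}
\begin{enumerate}[(1)]
\item The matching condition of~\cite{CHP} asks for two partitions of the
unit segments of $e$, with parts of sizes $\ell(\varphi)$ and
$\ell(\psi)$, such that a part of the first and a part of the second
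share at most one segment. It implies~\eqref{eq:matching}, so every
polytope with admissible Minkowski decomposition data is covered. The
inequality is weaker: the partitions $(2,2)$ and $(3,1)$ of $4$ satisfy
it and cannot be matched.
\item Let $P$ be the simplex with vertices $(-1,-1,-1)$, $(2,-1,-1)$,
$(-1,1,-1)$ and $(0,0,1)$. It is given in~\cite[\S1.3]{CHP} as a
smoothable case that their theorem misses. Its edges of length greater
than $1$ are not dull, and three of its facets are
$\mathrm{A}$-triangles. The fourth facet carries the tight polynomials
$(1+x)^3+2y+cxy+y^2$ with $c=2,3$. Theorem~\ref{thm:three} applies to
both choices.
\end{enumerate}
\end{exa}

\subsection{Ideas of the proof}

We do not use a partial resolution of $X_P$. Instead we pass from a
Laurent polynomial to a family, and then back.

First we deform the anticanonical ring of $X_P$ using many mutations of
$f$ at once. The structure constants count punctured discs in the torus
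on which $f$ lives. This is a variant of the mirror algebras of
Gross--Hacking--Keel~\cite{GHK}, and especially of the naive counts of
Keel--Yu~\cite{KY} and Keel--White--Yu~\cite{KWY}. Factorisation in the
sense of Beilinson--Drinfeld~\cite{BD} takes the place of non-archimedean
geometry. The family is compatible with mutation, as is Filip's family
for affine $3$-folds~\cite{Fi1}.

We have no equations for the general fibre, so we examine it with arcs.
A lattice point $v\in P$ defines a family of arcs in the cone over $X_P$.
We count their deformations to a general fibre, with a weight $\tau$ for
each passage through the singular locus, and obtain a polynomial
$c_v(\tau)$. The sum $\sum c_v(\tau)x^v$ is an algebraic counterpart of
the disc potential of a Lagrangian torus, which is known to change by
mutations~\cite{Au,PT}. The finite-dimensional model of the arc space
that we use is Drinfeld's~\cite{Dr}.

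We show that this sum follows the given pattern of $f$ for every value of
$\tau$. We also show that a non-terminal singularity of the general fibre
forces it to depend on $\tau$. Rigidity rules this out.

\subsection{Plan of the paper}

Section~\ref{sec:algebra} constructs the algebra, and
Section~\ref{sec:family} turns it into an algebraic family.
Section~\ref{sec:arcs} counts arcs. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proof1} and Theorem~\ref{thm:three} in
Section~\ref{sec:proof2}.

\subsection{Notation and conventions}

We work over $\CC$. For a polytope $Q$ put
$\psi_Q(m)=\min_{v\in Q}\langle m,v\rangle$. Write $\tN=N\oplus\ZZ$ and
$\tM=M\oplus\ZZ$, and call the last coordinate the \emph{degree}. We
regard $N$ and $M$ as the parts of degree $0$.

Two tori occur: $T=\Spec\CC[N]$, with characters $x^v$, and
$\TT=\Spec\CC[\tM]$, with characters $\chi^m$. We put $w=\chi^{(0,1)}$.
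Cocharacters are written as exponents. If $\sigma$ is the cone over
$P\times\{1\}$, then $Y_P=\Spec\CC[\sigma^\vee\cap\tM]$ is the
anticanonical cone over $X_P$. It is Gorenstein, with toric boundary
$\{w=0\}$.

\section{The algebra of a set of walls}\label{sec:algebra}

\subsection{Statement of purpose}

We deform the product of $\CC[M]$, with one parameter for each
\emph{wall}. Proposition~\ref{pro:algebra} shows that the new product is
associative and respects the filtration defined by $P$.
Proposition~\ref{pro:invariance} describes its behaviour under mutation.

\subsection{The product}

A \emph{loop} is a point $x\in T(\CC((\zeta)))$. It is uniquely of the
form $\zeta^mu(\zeta)$ with $u\in T(\CC[[\zeta]])$. We call $m\in M$ its
\emph{order} and $u(0)$ its \emph{leading coefficient}. A Laurent
polynomial with Newton polytope $P$ vanishes to order at least
$\psi_P(m)$ on such a loop, with equality if $u(0)$ is general.

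\begin{dfn}
A \emph{wall} is a pair $E=(m_E,H_E)$, where $m_E\in M$ and
$H_E\subset T$ is an irreducible hypersurface. We call $m_E$ its order. A
loop has \emph{type} $E$ if it has order $m_E$ and leading coefficient in
$H_E$. A Laurent polynomial is \emph{regular along} $E$ if it has no pole
on any loop of type $E$.
\end{dfn}

The loops of type $E$ form the irreducible scheme $H_E\times\AA^\infty$,
and regularity can be tested on a dense open subset. Every Laurent
polynomial is regular along the walls of order $0$. If $f$ is mutable
with respect to $(m,h)$ and $h$ is irreducible, then $f$ is regular along
$(m,\{h=0\})$. Indeed, the part of $f$ on which $m=-i<0$ is divisible by
$h^i$.

Let $I$ be a finite set. Each $i\in I$ is either \emph{free}, labelled by
a vector $m_i\in M$, or \emph{bound}, labelled by a wall $(m_i,H_i)$. Let
$G_I$ be the smooth irreducible variety of pairs
\[
z\in\AA^I,\qquad u\in T\Bigl(\CC[\zeta]\big/\prod_{i\in I}(\zeta-z_i)\Bigr)
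\]
We think of $(z,u)$ as the map $x=u\prod(\zeta-z_i)^{m_i}$. When the
$z_i$ are distinct, giving $u$ is the same as giving the leading
coefficients
\[
\mathrm{ev}_i=u(z_i)\prod_{j\neq i}(z_i-z_j)^{m_j}\in T
\]
Let $Z_I\subset G_I$ be the closure of the locus where the $z_i$ are
distinct and $\mathrm{ev}_i\in H_i$ for all bound $i$. It is an
irreducible variety, and its codimension is the number of bound points.
Let $\Delta_I\subset G_I$ be the locus where all the $z_i$ are equal. It
is irreducible of codimension $|I|-1$.

These varieties \emph{factorise}. Given a partition $I=\coprod I_\alpha$,
restrict to the open set where points in different parts are distinct.
Multiplying $u$ by $\prod_{j\notin I_\alpha}(\zeta-z_j)^{m_j}$ and using
the Chinese remainder theorem, we identify $G_I$ with
$\prod G_{I_\alpha}$ and $Z_I$ with $\prod Z_{I_\alpha}$.

If $I$ has exactly two free points $1,2$, then
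$\dim\Delta_I=\dim Z_I-1$. Define $n_I\geq0$ to be the coefficient of
$\Delta_I$ in the divisor of $z_1-z_2$ on $Z_I$. It is zero if
$\Delta_I\not\subset Z_I$.

Fix a finite set $\cW$ of walls. For $k\in\NN^\cW$ write
$n(m_1,m_2;k)=n_I$, where $I$ has two free points labelled $m_1,m_2$ and
$k_E$ bound points labelled $E$. On the $t$-adic completion of the free
$\CC[[t_E\mid E\in\cW]]$-module with basis $\vt_m$, $m\in M$, define
\begin{equation}\label{eq:product}
\vt_{m_1}\vt_{m_2}=\sum_k n(m_1,m_2;k)\,\frac{t^k}{k!}\,
\vt_{m_1+m_2+\sum k_Em_E}
\end{equation}
At $t=0$ this is the product of $\CC[M]$.

\begin{pro}\label{pro:algebra}
\begin{enumerate}[(1)]
\item The product~\eqref{eq:product} is commutative and associative, with
unit $\vt_0$.
\item Let $f$ have Newton polytope $P$ and be regular along all the walls
in $\cW$. If $\vt_m$ occurs in~\eqref{eq:product}, then
$\psi_P(m)\geq\psi_P(m_1)+\psi_P(m_2)$.
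\end{enumerate}
\end{pro}

\begin{proof}
Commutativity is clear. Suppose that $m_1=0$ and $n_I\neq0$, and put
$I'=I\smallsetminus\{1\}$. Forgetting $z_1$ shows that
$\Delta_{I'}\subset Z_{I'}$. These varieties are irreducible of the same
dimension, so they are equal and there are no bound points. Thus $\vt_0$
is a unit element.

Now let $I$ have three free points $1,2,3$, and bound points given by
$k$. For $A\subset I$ containing $1$ and $2$ but not $3$, form $I/A$ by
collapsing $A$ to a free point labelled $\sum_{i\in A}m_i$. The
coefficient of $t^k/k!$ in $(\vt_{m_1}\vt_{m_2})\vt_{m_3}$ is
$\sum_An_An_{I/A}$ times the basis element indexed by $\sum_{i\in I}m_i$.
We show that this number is symmetric in $1,2,3$.

Let $W$ be a component of the divisor $z_1=z_2$ on $Z_I$. Partition $I$
according to the coincidences among the $z_i$ at a general point of $W$.
Under factorisation, $W$ lies in
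$\prod(Z_{I_\alpha}\cap\Delta_{I_\alpha})$. The codimension of
$Z_{I_\alpha}\cap\Delta_{I_\alpha}$ in $Z_{I_\alpha}$ is at least $1$ if
$|I_\alpha|\geq2$, and at least $2$ if $I_\alpha$ has three free points.
Hence only one part $A$ has more than one element, $3\notin A$, and $W$
is the closure $W_A$ of $\Delta_A\times\prod_{i\notin A}Z_{\{i\}}$.
Therefore the divisor of $z_1-z_2$ on $Z_I$ is $\sum n_AW_A$.

The locus in $G_I$ where the points of $A$ coincide is an affine bundle
over $G_{I/A}$, and $W_A$ is the inverse image of $Z_{I/A}$. So $z_1-z_3$
is not identically zero on $W_A$, and its order along $\Delta_I$ is
$n_{I/A}$. It follows that $\sum n_An_{I/A}$ is the Hilbert--Samuel
multiplicity of the parameter ideal $(z_1-z_2,z_1-z_3)$ on $Z_I$ along
$\Delta_I$, see~\cite[\S7.1]{Fu}. This ideal is symmetric, which
proves~(1).

For~(2), assume that $n_I\neq0$. Choose a $\CC[[r]]$-point of $Z_I$ whose
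closed point is general in $\Delta_I$ and whose generic point has
distinct $z_i$. Translate $\zeta$ so that the $z_i$ vanish at $r=0$, and
lift $u$ to $T(\CC[[r,\zeta]])$. The function
\[
f(x)\,(\zeta-z_1)^{-\psi_P(m_1)}(\zeta-z_2)^{-\psi_P(m_2)}
\]
has no pole along any of the curves $\zeta=z_i$, so it lies in
$\CC[[r,\zeta]]$. At $r=0$ it vanishes to order
$\psi_P(m)-\psi_P(m_1)-\psi_P(m_2)$, and so this number is non-negative.
\end{proof}

\subsection{Mutation}

Fix a primitive $m_0\in M$ and an irreducible $h\in\CC[m_0^\perp\cap N]$.
Put $Q=\Newt h$, $H=\{h=0\}$ and $E_0=(m_0,H)$. If $f'=\mu_{m_0,h}(f)$,
then $f'(x')=f(x)$, where
\[
x'=x\cdot h(x)^{-m_0}
\]
For a wall $E$, let $e(E)$ be the order of $h$ on a general loop of type
$E$.

\begin{lem}\label{lem:walls}
The map $x\mapsto x'$ identifies the loops of order $m$ birationally with
the loops of order $m'=m-\psi_Q(m)m_0$. It identifies the loops of type
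$E$ birationally with the loops of type $E'$, for a wall $E'$ of order
$m_E-e(E)m_0$.

The map $E\mapsto E'$ is a bijection on walls. It takes $E_0$ to $(0,H)$
and $(0,H)$ to $(-m_0,H)$. For every other wall, $m_{E'}=0$ if and only
if $m_E=0$.
\end{lem}

\begin{proof}
Let $h_m$ be the part of $h$ on which $m$ is minimal. On the loops of
order $m$ with $h_m(u(0))\neq0$, the map is an isomorphism onto the
corresponding set of loops of order $m'$. It acts on leading coefficients
by the automorphism $u\mapsto u\cdot h_m(u)^{-m_0}$ of $\{h_m\neq0\}$.
This proves the first assertion. It also proves the second when $h_{m_E}$
does not vanish identically on $H_E$.

Otherwise $H_E$ is a component of $\{h_{m_E}=0\}$, so it is invariant
under the cocharacter $m_0$. Then $E'=(m_E-e(E)m_0,H_E)$. In both cases
the inverse comes from $(-m_0,h)$.

Finally, if $m_E$ or $m_{E'}$ vanishes, then $m_E\in\ZZ m_0$. In that
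case $e(E)=1$ if $H_E=H$, and $e(E)=0$ otherwise.
\end{proof}

In particular, if $f$ and $f'$ are Laurent polynomials with Newton
polytopes $P$ and $P'$, then $\psi_{P'}(m')=\psi_P(m)$. Moreover $f$ is
regular along $E$ if and only if $f'$ is regular along $E'$.

Let $I$ have two free points. Put $e_i=\psi_Q(m_i)$ for a free point and
$e_i=e(E)$ for a point labelled $E$, and define
\[
\delta(I)=\psi_Q\Bigl(\sum_{i\in I}m_i\Bigr)-\sum_{i\in I}e_i
\]

\begin{lem}\label{lem:zeros}
If $n_I\neq0$ then $\delta=\delta(I)\geq0$. Adding to $I$ a set of $j$
points labelled $(0,H)$ multiplies $n_I$ by
$\delta(\delta-1)\cdots(\delta-j+1)$.
\end{lem}

\begin{proof}
We may compute on the smooth cover on which the coordinates of $u$ are
polynomials of large degree. If $n_I=0$, forgetting the new points shows
that the new number is zero too. Otherwise, work near a general point of
$\Delta_I$. The function
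\begin{equation}\label{eq:hhat}
\hat h=h(x)\prod_{i\in I}(\zeta-z_i)^{-e_i}
\end{equation}
is regular in $\zeta$ near the $z_i$ at all points of $Z_I$, because
divisibility by a monic polynomial is a closed condition. At our point of
$\Delta_I$ it has a zero of order $\delta$. So $\delta\geq0$, and $\hat h$
has $\delta$ zeros near the $z_i$ at neighbouring points.

At a general point of $Z_I$ these zeros differ from the $z_i$, by the
definition of $e_i$. They are simple, because the $1$-jet of $u$ at a
further point can be prescribed freely. Thus the new variety is locally
the finite cover of $Z_I$ that chooses an ordered set of $j$ of these
zeros. The inverse image of $\Delta_I$ is the new diagonal, and it maps
isomorphically to $\Delta_I$. The projection formula gives the result.
\end{proof}

Suppose that $E_0\in\cW$ and that all the walls in $\cW$ have nonzero
order. Let $\cW'$ consist of $(-m_0,H)$ and of the $E'$ with
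$E\in\cW\smallsetminus\{E_0\}$. Denote by $s$ the parameter of $E_0$ and
by $s'$ that of $(-m_0,H)\in\cW'$. Denote the other parameters by $t_E$
and $t'_{E'}$.

\begin{pro}\label{pro:invariance}
\begin{enumerate}[(1)]
\item The structure constants for $\cW$ lie in $\CC[s][[t]]$, and those
for $\cW'$ lie in $\CC[s'][[t']]$.
\item Over $\CC[s^{\pm1}][[t]]$ the two products are identified by
\[
s'=s^{-1},\qquad t'_{E'}=s^{-e(E)}t_E,\qquad
\vt'_{m'}=s^{\psi_Q(m)}\vt_m
\]
\item At $t=0$ the product is that of the rational functions
\begin{equation}\label{eq:theta}
\vt_m=\chi^m(1+s\chi^{m_0})^{-\psi_Q(m)}
\end{equation}
\end{enumerate}
\end{pro}

\begin{proof}
Let $I$ have $k_0$ points labelled $E_0$, and $k_E$ points labelled $E$
for $E\neq E_0$. Put $m=\sum m_i$ and $\delta=\delta(I)$. Then
\begin{equation}\label{eq:balance}
k_0+\delta=\psi_Q(m)-\psi_Q(m_1)-\psi_Q(m_2)-\sum_{E\neq E_0}k_Ee(E)
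\end{equation}
The right side does not depend on $k_0$, so~(1) follows from
Lemma~\ref{lem:zeros}.

Assume that $\delta\geq0$. Form $\hat I$ by adding $\delta$ points
labelled $(0,H)$ to $I$, and form $\hat I'$ by mutating all the labels of
$\hat I$. Then $\hat I'$ consists of $k_0$ points labelled $(0,H)$ and of
a set $I'$ with walls in $\cW'$. The set $I'$ has $\delta$ points
labelled $(-m_0,H)$, and $\delta(I')=k_0$. The construction is
symmetric in $I$ and $I'$.

We claim that $n_{\hat I}=n_{\hat I'}$. Let $u$ now take values in the
completion of $\CC[\zeta]$ along $\prod(\zeta-z_i)$. This replaces
$Z_{\hat I}$ by $Z_{\hat I}\times\AA^\infty$ and does not change the
multiplicity. Consider the open subset where the
function~\eqref{eq:hhat}, formed with $\hat I$, is a unit. Since
$\delta(\hat I)=0$, this subset contains the generic point of the diagonal
whenever $Z_{\hat I}$ does. By Lemma~\ref{lem:walls} and density, the map
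$(z,u)\mapsto(z,u\cdot\hat h^{-m_0})$ sends it to the corresponding open
subset for $\hat I'$. The inverse is $(z,u)\mapsto(z,u\cdot\hat h^{m_0})$.
On the diagonal the map is the birational map of Lemma~\ref{lem:walls} on
loops of order $m$. The claim follows.

By Lemma~\ref{lem:zeros} we obtain $n_I/k_0!=n_{I'}/\delta!$. Together
with~\eqref{eq:balance}, this is~(2).

For~(3), note that $H$ is invariant under $m_0$. So, if all the bound
points are labelled $E_0$, then $Z_I$ does not change when we relabel
them $(0,H)$. Lemma~\ref{lem:zeros} gives
$n(m_1,m_2;k)/k!=\binom{\delta_0}{k}$, where
$\delta_0=\psi_Q(m_1+m_2)-\psi_Q(m_1)-\psi_Q(m_2)$. This is how the
linearly independent functions~\eqref{eq:theta} multiply.
\end{proof}

\section{The family attached to a pattern}\label{sec:family}

\subsection{Statement of purpose}

Let $f$ have Fano Newton polytope $P$ and follow a given pattern, with
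polynomials $f_a$ and Newton polytopes $P_a$. In this section and the
next we assume that all the factors are irreducible. We construct a
single family, over a normal variety, that contains all the cones
$Y_{P_a}$ and, for every edge, a pencil joining its two ends.

\subsection{The pencil of an edge}\label{sec:pencil}

By Lemma~\ref{lem:walls}, every $P_a$ has the origin in its interior. Let
$\sigma_a$ be the cone over $P_a\times\{1\}$. Consider an edge $a\to b$
with label $(m_0,Q)$. For $s\in\CC$, the functions~\eqref{eq:theta} with
$m\in\sigma_a^\vee\cap\tM$ span a graded ring, by
Propositions~\ref{pro:algebra} and~\ref{pro:invariance}. Let $Y_s$ be its
spectrum, so that $Y_0=Y_{P_a}$. The identity
\begin{equation}\label{eq:symmetric}
s^{\psi_Q(m)}\vt_m=\chi^{m'}(1+s^{-1}\chi^{-m_0})^{-\psi_Q(m')}
\end{equation}
shows that, for $s\neq0$, the data $(P_b,-m_0,Q,s^{-1})$ define the same
variety, with the same rational functions $\chi^m$. We put
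$Y_\infty=Y_{P_b}$. Compare Ilten's pencil~\cite{Il}.

Subdivide $\sigma_a^\vee$ into the cones on which $\psi_Q$ is linear. On
each of them $\vt_{m_1}\vt_{m_2}=\vt_{m_1+m_2}$. Fix $j_0$ so large that,
for all nodes and edges, the monoids of lattice points of
$\sigma_a^\vee$ and of these cones are generated in degree at most $j_0$.
The $\vt_m$ with $m\in\sigma_a^\vee$ of degree $1,\dots,j_0$ then generate
the ring. We call them the \emph{generators}. One of them is $w$.

For $s\neq0$, the locus in $Y_s$ where no generator vanishes is the open
subset $\{1+s\chi^{m_0}\neq0\}$ of $\TT$, so it is smooth. Indeed, the
multiplicative group spanned by the generators contains every $\vt_m$
with $m\in\tM$. In particular it contains $\chi^{m_0}$ and, since
$\psi_Q$ is not linear, a positive power of $1+s\chi^{m_0}$.

\subsection{Algebraisation}

The bijections $m\mapsto m'$ identify the sets of generators at all the
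nodes. Let $\AA$ be the graded affine space with these coordinates, and
let $\GG$ be the torus that rescales them.

\begin{pro}\label{pro:family}
There are a normal projective variety $S$, a homogeneous closed subscheme
$\cY\subset S\times\AA$ flat over $S$, and morphisms $o_a\colon\GG\to S$
with the following properties.
\begin{enumerate}[(1)]
\item The fibre over $o_a(g)$ is $Y_{P_a}$, with its generators rescaled
by $g$.
\item For every edge $a\to b$ there is a morphism to $S$ from a
$\GG$-torsor over $\PP^1$, which restricts to $o_a$ over $0$ and to $o_b$
over $\infty$. At a point above $s\in\PP^1$, the fibre of $\cY$ is $Y_s$
with its generators rescaled.
\end{enumerate}
\end{pro}

\begin{proof}
Identify the walls at different nodes by Lemma~\ref{lem:walls}. An edge
$a\to b$ with factor $h$ determines two walls, which at $a$ are $(m_0,H)$
and $(0,H)$. Let $\cW$ be the set of all these walls, and let $\cW_a$
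consist of those that have nonzero order at $a$. Every $f_a$ is regular
along all the walls in $\cW$. For every edge, $\cW_a$ and $\cW_b$ are
related as in Proposition~\ref{pro:invariance}.

Put $R_a=\CC[[t_E\mid E\in\cW_a]]$. By Proposition~\ref{pro:algebra}, the
elements $\vt_mw^j$ with $\psi_{P_a}(m)+j\geq0$ span a graded
$R_a$-algebra whose graded pieces are free of finite rank. For an edge
$a\to b$, this algebra is already defined over
$R_{ab}=\CC[s][[t]]\subset R_a$. The algebra of $b$ is defined over
$R_{ba}=\CC[s'][[t']]\subset R_b$. By Nakayama's lemma, all these
algebras are generated in degree at most $j_0$.

The homogeneous quotients of a positively graded polynomial ring whose
graded pieces are locally free of given ranks are parametrised by a
projective scheme~\cite[Theorem~1.1 and Corollary~1.2]{HS}. We obtain
morphisms to this scheme from $\GG\times\Spec R$, for each of the rings
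$R$ above. Consider the injections
\[
R_a\supset R_{ab}\subset\CC[s^{\pm1}][[t]]\supset R_{ba}\subset R_b
\]
By Proposition~\ref{pro:invariance}(2), the morphisms are compatible with
them, up to translation in $\GG$ by the one-parameter subgroup
$s^{\psi_Q}$. Hence their images all have the same closure, which is
irreducible. Let $S$ be its normalisation.

The schemes $\GG\times\Spec R$ are normal and dominate the closure. So
the morphisms lift uniquely to $S$, and the lifts are still compatible.
Setting all the parameters to zero gives $o_a$. Setting $t=0$ and $t'=0$
gives two copies of $\GG\times\AA^1$, which glue to the torsor in~(2).
\end{proof}

We denote the fibres by $\cY_t$. Replace $S$ by an affine open subset
containing the points $o_a(1)$. We shall shrink it further without
comment. Normality, the Gorenstein property and rational singularities
are open conditions on fibres (see~\cite{El} for the last), and by
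homogeneity they can be checked at the vertex. So we may assume that
every $\cY_t$ is a Gorenstein variety of dimension $d+1$ with rational,
hence canonical, singularities~\cite[Corollary~5.24]{KM}.

\section{Counting arcs}\label{sec:arcs}

\subsection{Statement of purpose}

We attach to every node $a$ a Laurent polynomial $g_a$ with coefficients
in $\NN[\tau]$. The aim is Proposition~\ref{pro:crossing}, which says
that these polynomials follow the pattern.

\subsection{A finite-dimensional model}

This subsection adapts~\cite{Dr}. Choose a point in the open torus of
each fibre $\cY_{o_a(1)}$. The morphism $\cY\to S$ is smooth at these
finitely many points. So we can choose linear coordinates
$\xi_1,\dots,\xi_{d+1},\eta_1,\dots,\eta_l$ on $\AA$, elements
$\mathbf F=(F_1,\dots,F_l)$ of the ideal $I_\cY$, and a function $J$ on
$S\times\AA$, such that:
\begin{enumerate}[(a)]
\item $J$ does not vanish at the chosen points;
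\item $J$ is divisible by $\det(\partial\mathbf F/\partial\eta)$ and by
the product of the generators;
\item $J\cdot I_\cY\subset(F_1,\dots,F_l)$.
\end{enumerate}
In particular $J$ vanishes on the singular locus of every fibre.

Fix $e\geq1$. For a $\CC$-algebra $R$, let $\cL^e(R)$ be the set of
triples $(t,q,\gamma)$ of the following kind. First, $t\in S(R)$ and
$q\in R[\zeta]$ is monic of degree $e$. Next, $\gamma$ is a point of
$\cY_t$ with values in the $q$-adic completion of $R[\zeta]$, and
$J(\gamma)$ is $q$ times a unit. A complex point of $\cL^e$ is thus a
finite collection of formal arcs in one fibre, one at each root of $q$.
Let $\cN^e(R)$ be the set of truncations
$(t,\,q,\,\xi\bmod q^3,\,\eta\bmod q^2)$ of elements of $\cL^e(R)$.

\begin{lem}\label{lem:model}
The functor $\cN^e$ is a scheme of finite type, and
$\cL^e\cong\cN^e\times\AA^\infty$.
\end{lem}

\begin{proof}
Let $B$ be the multiple of the adjugate of $\partial\mathbf F/\partial\eta$
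whose product with this matrix is $J$. Represent a truncation by
polynomials $(\xi,\eta)$ of degrees less than $3e$ and $2e$. They must
satisfy
\[
J(\xi,\eta)\equiv q\cdot(\text{unit})\bmod q^2,\qquad
(B\mathbf F)(\xi,\eta)\equiv0\bmod q^3
\]
These conditions define a scheme of finite type. Assume that they hold,
and change $\xi$ by any multiple of $q^3$. After division by $q^3$, the
equation $B(\xi,\eta)\,\mathbf F(\xi,\eta+q^2\theta)=0$ reads
\[
(\text{unit})\cdot\theta=(\text{constant})+q\cdot(\text{polynomial in }\theta)
\]
It has a unique $q$-adic solution $\theta$. Since $q$ is not a zero
divisor, the solution satisfies $\mathbf F=0$, and it lies on $\cY$
by~(c).
\end{proof}

We usually omit $e$, and we use the same name for a collection of arcs
and its truncation. A holomorphic family of small discs in the fibres of
$\cY$, not contained in $\{J=0\}$, defines a map to $\cN$: take for $q$
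the Weierstrass polynomial of $J(\gamma)$. On $\cN$ we have the
constructible function
\[
\varepsilon=\#\{z\mid q(z)=0\text{ and }\gamma(z)\in\Sing\cY_t\}
\]

\subsection{Multiplicities}

Let $p\in\cN_t$ be a point at which the reduced fibre is smooth, of
dimension $c$. Choose a morphism $\rho$ from a neighbourhood of $p$ in
$\cN$ to $\AA^c$ that is \'etale at $p$ on the reduced fibre. Then
$\cN\to S\times\AA^c$ is a finite map of analytic germs at $p$. The
target is normal, hence locally irreducible. So, away from a proper
analytic subset, the reduced germ is a covering (possibly empty) of a
connected manifold, and $\varepsilon$ is locally constant on it. Define
\[
\mult(p)=\sum_{p'}\tau^{\varepsilon(p')}\in\NN[\tau]
\]
where $p'$ runs through a fibre of this covering.

\begin{lem}\label{lem:mult}
\begin{enumerate}[(1)]
\item Let $t'$ be any point near $t$, and let $b$ be general near
$\rho(p)$. If $p_1,\dots,p_k$ are the points near $p$ that lie over
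$(t',b)$, then $\mult(p)=\sum\mult(p_j)$.
\item There is a dense open $S^\circ\subset S$ such that
$\mult(p)=\tau^{\varepsilon(p)}$ whenever $t\in S^\circ$ and $p$ is
general in a component of $\cN_t$.
\item The polynomial $\mult(p)$ does not depend on $\rho$. It is locally
constant on the smooth locus of the reduced fibre.
\item The multiplicity of a collection of arcs is the product of the
multiplicities of the arcs. An arc centred at a smooth point of $\cY_t$
has multiplicity $1$.
\end{enumerate}
\end{lem}

\begin{proof}
For general $b$, the reduced fibre over $t'$ is \'etale over $\AA^c$ at
each $p_j$. Counting the points over a general point near $(t',b)$
gives~(1).

The locus where $\cN_{\mathrm{red}}\to S$ is smooth and $\varepsilon$ is
locally constant is dense in the general fibre. This gives~(2).

Let $t'$ tend to $t$ along a curve that meets $S^\circ$. Consider the
union of the $c$-dimensional components of $\cN_{t'}$ on which
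$\varepsilon$ is generically $j$. By~(1) and~(2), the coefficient of
$\tau^j$ in $\mult(p)$ is the coefficient, in the limit cycle of this
union, of the component of $\cN_t$ through $p$. This gives~(3).

By the Chinese remainder theorem, the germ of $\cN$ at a collection of
arcs is the fibre product over $S$ of the germs at the single arcs, and
$\varepsilon$ is additive. An arc centred at a smooth point deforms
without obstruction over Artin rings, and $q$ is then determined by
Weierstrass preparation. So $\cN\to S$ is smooth at such an arc, and
$\varepsilon=0$ nearby. This gives~(4).
\end{proof}

The description by limit cycles is algebraic, and all our data are
defined over a countable field. Consequently $\mult$, where defined,
takes a single value at the very general points of an irreducible
algebraic family of arcs. This remains true when the fibre varies in the
family.

\subsection{Arcs in a pencil}

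For $v\in P_a\cap N$, an \emph{arc of type $v$} in $Y_{P_a}$ is an arc
\[
(\zeta-z)^{(v,1)}u(\zeta),\qquad u\in\TT(\CC[[\zeta-z]])
\]
We find all its deformations in the pencil of an edge $a\to b$ with label
$(m_0,Q)$. The case $s=0$ below does not involve the edge.

\begin{lem}\label{lem:discs}
Let $\cO=\CC[[r]]$ and $s\in r\cO$. Let $\gamma$ be an
$\cO[[\zeta]]$-point of $Y_s$ that reduces modulo $r$ to an arc of type
$v$. Put $i=\langle m_0,v\rangle$. After a finite extension of $\cO$,
there are $z$ in the maximal ideal and $u\in\TT(\cO[[\zeta]])$ such that
the following hold.
\begin{enumerate}[(1)]
\item If $s=0$ or $i\geq0$, then $\gamma=(\zeta-z)^{(v,1)}u$.
\item If $s\neq0$ and $i<0$, then
\begin{equation}\label{eq:disc}
\gamma=(\zeta-z)^{(v_0,1)}\,\prod_{j=1}^{|i|}(\zeta-z_j)^{v_j}\cdot u
\end{equation}
where $z_1,\dots,z_{|i|}$ are the roots of
$(\zeta-z)^{|i|}=-s\chi^{m_0}(u)$, and the $v_j\in N$ satisfy
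\begin{equation}\label{eq:choices}
v_0+|i|Q\subset P_a,\qquad v_1,\dots,v_{|i|}\in Q,\qquad
v_0+v_1+\cdots+v_{|i|}=v
\end{equation}
\end{enumerate}
Conversely, each of these expressions defines a point of $Y_s$.
\end{lem}

\begin{proof}
The functions $\chi^m$ are units on the total space of the pencil along
the open torus of $Y_0$. By Weierstrass preparation we can therefore
write, after a finite extension,
\[
\gamma=u\prod_\alpha(\zeta-\alpha)^{v_\alpha}
\]
Here $\alpha$ runs through the maximal ideal, almost all $v_\alpha\in\tN$
vanish, and $\sum v_\alpha=(v,1)$. We may assume that the zeros of
$1+s\chi^{m_0}(\gamma)$ are defined over $\cO$ too. Let $k_\alpha$ be the
order of this function at $\alpha$. By~\eqref{eq:theta}, such an
expression is a point of $Y_s$ if and only if
\[
\langle m,v_\alpha\rangle\geq k_\alpha\psi_Q(m)\quad
\text{for all $\alpha$ and all }m\in\sigma_a^\vee
\]
For $k_\alpha\geq0$ this means $v_\alpha\in\sigma_a+k_\alpha Q$. For
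$k_\alpha<0$ it means $v_\alpha+|k_\alpha|Q\subset\sigma_a$.

In both cases $v_\alpha$ has non-negative degree. So there is one point
$z$ where the degree is $1$, and elsewhere the degree is $0$. At a point
of degree $0$ we cannot have $k_\alpha<0$, since $Q$ is not a point.
Hence $v_\alpha\in k_\alpha Q\subset m_0^\perp$ for $\alpha\neq z$, and
\[
\chi^{m_0}(\gamma)=(\zeta-z)^i\chi^{m_0}(u)
\]
In case~(1), $1+s\chi^{m_0}(\gamma)$ is a unit. In case~(2), it has a pole
of order $|i|$ at $z$ and $|i|$ simple zeros $z_j$. The conditions above
then become~\eqref{eq:choices}.
\end{proof}

Let $p\in\cN_{o_a(g)}$ be a general arc of type $v$, with $z=0$. By
Lemma~\ref{lem:model}, an $\cO$-point of $\cN$ centred at $p$ lifts to
$\cL$ with prescribed reduction. The completion of $\cO[\zeta]$ along $q$
is $\cO[[\zeta]]$, so Lemma~\ref{lem:discs} applies. The case $s=0$ shows
that, near $p$, the reduced fibre is the closure $C_v$ of the set of
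general arcs of type $v$. So $\mult(p)$ is defined.

\begin{dfn}
Let $c_v\in\NN[\tau]$ be the multiplicity of a general arc of type $v$ in
$\cY_{o_a(g)}$, for very general $g\in\GG$. Put
\[
g_a=\sum_{v\in P_a\cap N}c_v\,x^v
\]
\end{dfn}

If $v$ is a vertex of $P_a$, the arc is centred at a general point of a
toric divisor, and so $c_v=1$.

\begin{pro}\label{pro:crossing}
For every edge $a\to b$ with label $(m_0,Q)$, there is a Laurent
polynomial $h_\tau$ with coefficients in $\NN[\tau]$, Newton polytope $Q$
and vertex coefficients $1$, such that $g_b=\mu_{m_0,h_\tau}(g_a)$.
\end{pro}

\begin{proof}
\textsc{Step 1: two kinds of arcs.} Consider the fibre $Y_s$ at a very
general point of the torsor in Proposition~\ref{pro:family}(2). It
contains the following families of arcs.
\begin{enumerate}[(i)]
\item The general arcs $(\zeta-z)^{(v,1)}u$, for those $v\in N$ for which
they lie in $Y_s$. By the proof of Lemma~\ref{lem:discs}, the condition
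is $v+\max(0,-\langle m_0,v\rangle)Q\subset P_a$.
\item For $v\in Q\cap N$, the arcs $(\zeta-z)^vu$ on which
$1+s\chi^{m_0}$ has a simple zero.
\end{enumerate}
Each family is irreducible; for~(ii) this holds because $m_0$ is
primitive. Let $\kappa_v$ and $\lambda_v$ be their very general
multiplicities. Step~3 shows that these are defined. Put
\[
g^\natural=\sum\kappa_vx^v,\qquad h_\tau=\sum_{v\in Q\cap N}\lambda_vx^v
\]
and let $g^\natural_i$ be the part of $g^\natural$ on which $m_0=i$. We
shall prove that
\begin{equation}\label{eq:half}
g_a=\sum_ig^\natural_i\,h_\tau^{\max(0,-i)}
\end{equation}

\textsc{Step 2: the branches through a toric arc.} Fix a very general
$g\in\GG$ and a point $v\in P_a\cap N$. Put $i=\langle m_0,v\rangle$ and
assume that $i<0$. The case $i\geq0$ is the same, with a single branch
and no roots $z_j$. Let $\Gamma$ be a small disc with coordinate
$s^{1/|i|}$, mapped to $S$ along the line $\{g\}\times\AA^1$ of the
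torsor. Let $p$ be a general arc of type $v$ over $0\in\Gamma$, and put
$c=\dim C_v$.

Let $U$ be the space of pairs $(z,u)$, where the coordinates of $u$ are
polynomials of a fixed large degree. We take its germ at a general point,
which represents $p$. The map $U\to C_v$ is a submersion. The roots $z_j$
are holomorphic functions on $\Gamma\times U$. So, for every solution
$\mathbf v=(v_0,\dots,v_{|i|})$ of~\eqref{eq:choices},
formula~\eqref{eq:disc} gives a holomorphic map
\[
\Phi_{\mathbf v}\colon\Gamma\times U\to\cN\times_S\Gamma
\]
Restrict it to a slice of $U$ that maps isomorphically to the germ of
$C_v$. The image $W_{\mathbf v}$ maps isomorphically to the germ of
$\Gamma\times\AA^c$. Since $\cN\times_S\Gamma$ is finite over this germ,
$W_{\mathbf v}$ is one of its irreducible components. It therefore
contains the whole image of $\Phi_{\mathbf v}$.

There are no other components. Indeed, by Lemma~\ref{lem:discs}, every
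$\cO$-point centred at $p$ has the form~\eqref{eq:disc} or lies in $C_v$.
Changing $u$ by a multiple of $q^3\prod(\zeta-z_j)$ changes neither the
roots $z_j$ nor $\gamma$ modulo $q^3$. So we can take $(z,u)$ in $U$. (If
\eqref{eq:choices} has no solutions, there are no points near $p$ with
$s\neq0$.)

Different $W_{\mathbf v}$ are disjoint over $s\neq0$. Indeed the
generators divide $J$, so the truncation of $\gamma$ determines their
divisors. The point $z$ is the zero of $w$. At $z_j$ the generator
$\vt_m$ has order $\langle m,v_j\rangle-\psi_Q(m)$. These orders are not
all zero, and they determine $v_j$. The index $j$ is determined by the
argument of $(z_j-z)/s^{1/|i|}$.

\textsc{Step 3: the count.} Take $s$ small and very general. By
Lemma~\ref{lem:mult}(1), $c_v$ is the sum of the multiplicities of
general points of the fibres of the $W_{\mathbf v}$ over $s$. Such a point
is a smooth point of the reduced fibre of $\cN$, and hence so is each of
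its arcs. It consists of an arc of kind~(i) at $z$, arcs of kind~(ii) at
the $z_j$, and arcs at the other zeros of $J$. The last are centred where
no generator vanishes, so they have multiplicity $1$ by
\S\ref{sec:pencil}.

The degree of $u$ is large. By interpolation, the truncated arcs at $z$
and at the $z_j$ fill open subsets of their families. So
Lemma~\ref{lem:mult}(4) gives
\[
c_v=\sum_{\mathbf v}\kappa_{v_0}\lambda_{v_1}\cdots\lambda_{v_{|i|}}
\]
which is~\eqref{eq:half}. Every family~(i) occurs here for some $v$. So
does every family~(ii), because the mutability of $f_a$ provides a
solution of~\eqref{eq:choices} with $i<0$.

\textsc{Step 4: conclusion.} By~\eqref{eq:symmetric}, the families~(i)
and~(ii) are the same when seen from $s=\infty$. Hence
$g_b=\sum g^\natural_ih_\tau^{\max(0,i)}$.

It remains to show that $\lambda_v=1$ when $v$ is a vertex of $Q$. The
$m\in\sigma_a^\vee$ with $\psi_Q(m)=\langle m,v\rangle$ form a cone of
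full dimension. For these $m$, the value of $\vt_m$ at the centre of an
arc of kind~(ii) is $\chi^m(u(z)\beta^{-v})$, where $\beta$ is the
derivative of $1+s\chi^{m_0}(u)$ at $z$. The point $u(z)\beta^{-v}$ is
an arbitrary point of the hypersurface $1+s\chi^{m_0}=0$. So the centres
sweep out a divisor in the normal variety $Y_s$, and the general centre
is a smooth point.
\end{proof}

\begin{lem}\label{lem:bound}
The polynomial $g_a$ belongs to a finite set that depends only on $P_a$.
\end{lem}

\begin{proof}
We bound $c_v(1)$ and the degree of $c_v$. The number of points in a fibre
of a finite map of germs is at most the length of the central fibre. So
$c_v(1)$ is at most the length of $\cN_{o_a(g)}$ at the generic point of
$C_v$. By Lemma~\ref{lem:model}, this is the length of the local ring of
$\cL_{o_a(g)}$ at the generic arc of type $v$. That Artin ring represents
the infinitesimal deformations of this arc in $Y_{P_a}$, since $q$ is
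determined by the deformed arc. So it depends only on $P_a$ and $v$.

Let $e_0$ be the order of the Jacobian ideal of $Y_{P_a}$ on a general
arc of type $v$. It is at most the order of $J$. Choose an element of the
Jacobian ideal of $\cY/S$ that has order $e_0$ on our arc. It has $e_0$
small zeros on each nearby truncation, viewed as a polynomial map to
$\AA$. So $\varepsilon\leq e_0$ near the arc.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof1}

We prove the following more precise statement, which does not assume
rigidity.

\begin{thm}\label{thm:precise}
Let $f$ have Fano Newton polytope $P$ and follow a pattern $\Pi$. There
are a $\QQ$-Gorenstein deformation $\cX\to S$ of $X_P$ over an
irreducible variety, and a Laurent polynomial $g_\tau$ with coefficients
in $\NN[\tau]$, Newton polytope $P$ and constant term $0$, such that:
\begin{enumerate}[(1)]
\item for every integer $\tau\geq1$, $g_\tau$ follows $\Pi$ positively;
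\item $g_\tau$ belongs to a finite subset of $\NN[\tau][N]$ that depends
only on $P$;
\item if $g_\tau$ does not depend on $\tau$, the general fibre of $\cX$ is
a Fano variety with terminal singularities.
\end{enumerate}
\end{thm}

\begin{proof}
Subdivide each edge of $\Pi$ according to the irreducible factors of the
factor used by $f$. A polynomial that follows the new pattern positively
does the same for $\Pi$. So we may apply Sections~\ref{sec:family}
and~\ref{sec:arcs}. Let $a$ be the root, and let $g_\tau$ be $g_a$ with
its constant term removed. Mutations preserve constant terms. Hence~(1)
follows from Proposition~\ref{pro:crossing}, and~(2) from
Lemma~\ref{lem:bound}. Denote by $0\in S$ a very general point $o_a(g)$,
and shrink $S$ around it.

\smallskip

\textsc{Step 1: the projective family.} Write $\cY=\Spec\cA$ and
$\cX=\Proj\cA$. The vertices of $P$ are primitive, so the grading group
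$\CC^\times$ acts freely on $\cY_0=Y_P$ outside a subset of codimension
at least $2$. The canonical module of $Y_P$ is free on a generator of
degree $1$. Both properties extend to $\cY/S$ near $0$. It follows that
the fibres $\cX_t$ are normal, and that
$\cO_\cX(j)=\omega_{\cX/S}^{[-j]}$ is flat and commutes with base change.
So $\cX\to S$ is a $\QQ$-Gorenstein family of Fano varieties, and $\cY_t$
is the anticanonical cone over $\cX_t$. The weighted blow-up of the vertex
of $\cY_t$ has a crepant exceptional divisor, which we call the
\emph{vertex divisor}.

Suppose that $\cX_t$ is not terminal. Let $E$ be an exceptional divisor of
discrepancy at most $0$ on a resolution $\widetilde X\to\cX_t$. Sections
of $-jK_{\cX_t}$ are regular along $E$ as sections of
$-jK_{\widetilde X}$. So the birational map to $\cY_t$ from the total
space of $K_{\widetilde X}$ is a morphism at the generic point of the
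divisor $\widetilde E$ lying over $E$. This total space has a canonical
nowhere vanishing volume form, which corresponds to a generator of
$\omega_{\cY_t}$. Thus $\widetilde E$ is crepant over $\cY_t$. Its
valuation restricts to that of $E$ on the function field of $\cX_t$, so
it is exceptional and differs from the vertex divisor.

\smallskip

\textsc{Step 2: specialising a crepant divisor.} Terminality of fibres is
a constructible condition. Suppose that the general $\cX_t$ is not
terminal. We shall find $v\neq0$ such that $c_v$ is not constant.

Choose a smooth pointed curve $(\Gamma,0)\to(S,0)$ whose general point
has a non-terminal fibre and lies in $S^\circ$, for each of the finitely
many relevant values of $e$. The total space $\cY_\Gamma$ is Gorenstein
and canonical. By~\cite[Corollary~1.4.3]{BCHM} there is a projective
crepant birational morphism $\pi\colon\cY'\to\cY_\Gamma$ with $\cY'$
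terminal. Its general fibre is terminal, so it extracts all the crepant
divisors of $\cY_t$. Hence $\pi$ has an exceptional divisor $\cE_0$ whose
general fibre is the vertex divisor and, by Step~1, another exceptional
divisor $\cE_1$.

By inversion of adjunction, the pair $(\cY_\Gamma,\cY_0)$ is plt
\cite[Theorem~5.50]{KM}. So no exceptional divisor of $\pi$ lies over
$0\in\Gamma$, and $(\cY',\cY'_0)$ is plt. Therefore $\cY'_0$ is
normal~\cite[Proposition~5.51]{KM}, and $\cY'_0\to Y_P$ is birational and
crepant.

There are finitely many crepant divisors over $\cY_\Gamma$, so their
centres are $\CC^\times$-invariant. They dominate $\Gamma$, so they
contain the section of vertices. Thus each $\cE_j\cap\cY'_0$ is a
non-empty union of crepant exceptional divisors over $Y_P$. Such a
divisor has its centre in $\Sing Y_P\subset\{w=0\}$, so it is a log
canonical place of the toric pair. It is therefore the toric divisor
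$D_v$ of a vector $(v,1)$, with $v\in P\cap N$. The morphism
$\cY'\to\Gamma$ is smooth at the general point of $D_v$, because $\cY'_0$
is normal.

We claim that some $v\neq0$ occurs. Otherwise $\cE_0$ and $\cE_1$ both
meet $\cY'_0$ exactly in $D_0$, which maps to the vertex. Then both have
the section of vertices as their centre, and $w$ vanishes on both. So
$w|_{\cY'_0}$ vanishes to order at least $2$ along $D_0$. But this order
is $1$.

\smallskip

\textsc{Step 3: arcs through the singular locus.} Let $D_v\subset\cE_j$
with $v\neq0$. The general arcs of type $v$ are the images of the general
arcs in $\cY'_0$ that are transverse to $D_v$. Near a general point of
$D_v$, choose an analytic trivialisation of $\cY'\to\Gamma$. Use it to
move these arcs, represented by small holomorphic discs, to the nearby
fibres. We obtain a holomorphic map
\[
\Gamma\times C_v\to\cN\times_S\Gamma
\]
of germs, which is the identity over $0$. Its image maps isomorphically
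to the germ of $\Gamma\times\AA^c$.

A local equation of $\cE_j$ has an isolated zero on the central disc, so
every nearby disc meets $\cE_j$. Now $\pi(\cE_j)$ lies in the singular
locus of $\cY_\Gamma$, and hence in the singular loci of the fibres. So
$\varepsilon\geq1$ on the whole image. By Lemma~\ref{lem:mult}(1)
and~(2), $c_v$ contains a positive power of $\tau$. This proves~(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be rigid. It follows countably many patterns. Let $\Pi_k$ be the
union of the first $k$ of them, glued at their roots, and apply
Theorem~\ref{thm:precise} to $\Pi_k$. By~(2), the same $g_\tau$ occurs for
infinitely many $k$. By~(1), its values at $\tau=1,2,\dots$ follow
positively every pattern that $f$ follows. By rigidity there are only
finitely many such values, so $g_\tau$ does not depend on $\tau$. By~(3),
the general fibre of the corresponding family is terminal.

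If $P$ is reflexive then $X_P$ is Gorenstein, and so are the nearby
fibres. A Fano $3$-fold with Gorenstein terminal singularities is
smoothable by Namikawa~\cite[Theorem~11]{Na}. So, if $d=3$, the general
fibre lies in the closure of the locus of smooth varieties in the Hilbert
scheme of a pluri-anticanonical embedding. Hence so does $X_P$.
\end{proof}

\section{Proof of Theorem~\ref{thm:three}}\label{sec:proof2}

The polynomials $f_F$ have binomial coefficients along the edges. So they
glue to a Laurent polynomial $f$ with constant term $0$. We shall exhibit
one pattern that determines $f$.

For a facet $F$, let $m_F\in M$ be equal to $-1$ on $F$. Consider an edge
$e=F\cap G$ of length $\ell$, whose dual edge has length $k$. Let $x$ be
a primitive monomial parallel to $e$, and compute $\nu_p$, $\ell(\cdot)$
and $a(\cdot)$ along $e$. Put $a_F=a(f_F)$ and $a_G=a(f_G)$. These are the
maxima of $a$ over the irreducible factors, and they are at most $\ell$.
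For all $i\geq0$
\begin{equation}\label{eq:concave}
\nu_i(f_G)\geq\min\{\ell,\ 2i,\ i+\ell-a_G\}
\end{equation}
Indeed, $\nu_i(f_G)$ is a non-negative concave function of $i$, equal to
$\ell$ for $i\geq a_G$. Let $i<a_G$. If the increment from $i$ to $i+1$
is at least $2$, then $\nu_i(f_G)\geq2i$. Otherwise all later increments
are at most $1$, and $\ell-\nu_i(f_G)\leq a_G-i$.

\begin{lem}\label{lem:edge}
Write $f_F=\Phi\Psi$, where $\Psi$ is a product of some of the factors,
and put $L=\ell(\Psi)$. Let $p\geq1$ and $q=\nu_p(\Phi)$, and assume that
$q\geq p$. If $k=1$, assume also that
\begin{equation}\label{eq:other}
\nu_{q+L-p}(f_G)\geq q+L
\end{equation}
Then there is a sequence of mutations of $\mu_{m_F,\Psi}(f)$, all with
factor $1+x$, with the following property. If a Laurent polynomial admits
these mutations, and its part $\Phi'$ in the plane of $F$ has the same
Newton polygon as $\Phi$, then $\nu_p(\Phi')\geq q$.

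Condition~\eqref{eq:other} holds if $p+a_G\leq\ell$ and either $q+L=\ell$
or $q\geq2p$.
\end{lem}

\begin{proof}
Translating $\Newt\Psi$ inside $m_F^\perp$ changes the mutation by an
automorphism of $N$. So we may assume that $m_G$ has minimum $0$ on
$\Newt\Psi$. Then the affine functions $\alpha=m_F+1$ and $\beta=m_G+1$
are non-negative on the support of $\tilde f=\mu_{m_F,\Psi}(f)$. On the
plane $\alpha=0$, the lattice height above $e$ is $\beta/k$. On the plane
$\beta=0$ it is $\alpha/k$. Put $p'=kq-p\geq0$ and
\[
m=qm_F+p\,\frac{m_G-m_F}{k}\in M,\qquad\text{so that}\qquad
-m=q-\frac{p'\alpha+p\beta}{k}
\]
If $\alpha,\beta\geq1$ then $m\geq0$. So $\tilde f$ is mutable with
respect to $(m,1+x)$ if and only if $\nu_p\geq q$ on its part with
$\alpha=0$ and $\nu_{p'}\geq q$ on its part with $\beta=0$.

The first part is $\Phi$. The second is obtained from $f_G$ by
multiplying the row at height $j$ by $(1+x)^{L(kj-1)}$. So the second
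condition reads $\nu_{p'+kL}(f_G)\geq q+L$. For $k=1$ this
is~\eqref{eq:other}. For $k\geq2$ it follows from~\eqref{eq:concave},
because $q+L\leq\ell$ and $p'+kL\geq q+L$.

The mutation by $(m,1+x)$ is a composition of mutations in the primitive
direction of $m$. Any polynomial that admits them satisfies the first
condition, which is the required property. The last assertion follows
from~\eqref{eq:concave} and the definition of $a_G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
For every facet, order the irreducible factors:
$f_F=\varphi^{(1)}\cdots\varphi^{(r)}$. Our pattern has a chain for each
facet, which removes the factors $\varphi^{(r)},\dots,\varphi^{(2)}$ in
turn by mutations in the direction $m_F$. At the node where
$\Phi=\varphi^{(1)}\cdots\varphi^{(j)}$ remains, attach all the sequences
given by Lemma~\ref{lem:edge}, for all edges of $F$.

Let $g$ have Newton polytope $P$ and constant term $0$, and let it follow
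this pattern positively. Its part on $F$ factors as $g_F=\prod\varphi'$,
with one factor $\varphi'$ for each factor $\varphi$ of $f_F$. The two
have the same Newton polygon and vertex coefficients. We show that $g=f$.

\smallskip

\textsc{Step 1: $g$ has binomial coefficients along each edge $e$.}
Suppose that $k\geq2$ or $a_F+a_G\leq\ell$. Apply Lemma~\ref{lem:edge}
with $\Phi=f_F$, $p=a_F$ and $q=\ell$. It shows that $(1+x)^\ell$ divides
the part of $g$ on $e$, as required.

Otherwise $k=1$ and $a_F+a_G=\ell+1$. We may assume that $a_F\leq a_G$.
Call a factor \emph{critical} if it has positive length along $e$ and
attains the maximum $a_F$, respectively $a_G$. By hypothesis, a critical
factor is an $\mathrm{A}$-polynomial or has length $1$. If $a_F=1$, all
the factors of $f_F$ have length at most $1$ along $e$, and the claim is
clear.

Let $a_F\geq2$. The critical factors are then $\mathrm{A}$-polynomials of
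length $a_F$ or $a_G$, and of height $1$ above $e$. Since $a_G>\ell/2$,
there is only one in $f_G$, and $\nu_{a_G-1}(f_G)=\ell-1$. Let $n$ be
the number of critical factors of $f_F$. Take $\Phi=f_F$ and $p=a_F-1$,
so that $q=\ell-n\geq np$. If $n=1$, then~\eqref{eq:other} is the
equality just noted. If $n\geq2$, it holds because $q\geq2p$ and
$p+a_G=\ell$. Therefore
\[
\sum\nu_p(\varphi')\geq\ell-n
\]
On the other hand $\nu_p(\varphi')\leq\ell(\varphi)$ for every factor,
and $\nu_p(\varphi')\leq p=\ell(\varphi)-1$ for the $n$ critical ones. So
all these bounds are attained. Hence the part of each $\varphi'$ along
$e$ is divisible by $(1+x)^{\ell(\varphi)-1}$ when $\ell(\varphi)\geq1$.
Its extreme coefficients are $1$, so it is a monomial times
$(1+x)^{\ell(\varphi)}$.

\smallskip

\textsc{Step 2: $g_F=f_F$.} Let $\varphi=\varphi^{(j)}$, and assume by
induction that the earlier factors of $g_F$ and $f_F$ agree. We may
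assume that $\Newt\varphi$ is a polygon, so that $\nu_0(\varphi)=0$. Each
of its edges corresponds to an edge $e$ of $F$. By tightness, it is
enough to show that $\nu_p(\varphi')\geq\nu_p(\varphi)$ along $e$ for all
$p\geq1$.

Let $p_0$ be the largest $p$ with
$\nu_p(\varphi)-\nu_{p-1}(\varphi)\geq2$, or $0$ if there is none. Let
$1\leq p\leq p_0$ and take $\Phi=\varphi^{(1)}\cdots\varphi^{(j)}$. By
concavity $q\geq\nu_p(\varphi)\geq2p$. In particular $\varphi$ is not an
$\mathrm{A}$-polynomial, and $\ell(\varphi)\geq2$. If $e$ is dull, the
hypothesis therefore gives $p+a_G\leq a(\varphi)+a_G\leq\ell$. So
Lemma~\ref{lem:edge} applies. Cancelling the earlier factors, we get
$\nu_p(\varphi')\geq\nu_p(\varphi)$.

Now let $p>p_0$. By Step~1, $\varphi'-\varphi$ is divisible by $y$, in the
coordinates of \S\ref{sec:three}. Hence
\[
\nu_p(\varphi'-\varphi)\geq\nu_{p_0}(\varphi'-\varphi)+p-p_0
\geq\nu_{p_0}(\varphi)+p-p_0\geq\nu_p(\varphi)
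\]
and again $\nu_p(\varphi')\geq\nu_p(\varphi)$. Thus $\varphi'=\varphi$.

Every nonzero lattice point of $P$ lies on a facet, so $g=f$. Hence $f$
is rigid, and $X_P$ is smoothable by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
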